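\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\swapnumbers
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{xpl}[thm]{Example}
\newenvironment{enui}{\begin{enumerate}[(i)]}{\end{enumerate}}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\g{\mathfrak g}
\newcommand\BM{\overline M}
\newcommand\DM{\overline{\mathcal M}}
\newcommand\M{\mathcal M}
\newcommand\K{\mathcal K}
\newcommand\B{\mathcal B}
\newcommand\T{\mathcal T}
\newcommand\D{\mathfrak D}
\newcommand\ev{\operatorname{ev}}
\newcommand\IM{\operatorname{Im}}

\begin{document}

\title{A Quantum Kirwan Map: Existence for General Symplectic Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

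\begin{abstract}
Let a compact connected Lie group act in a Hamiltonian way on a symplectic manifold that is convex at infinity. Suppose that the momentum map is proper and that the action on its zero level is free. We prove that the Kirwan map deforms to a morphism of cohomological field theories from the equivariant Gromov--Witten theory of the manifold to the Gromov--Witten theory of its symplectic quotient. No monotonicity, asphericity or integrability is assumed. This settles both quantum Kirwan conjectures stated in Ziltener's memoir.

The morphism counts trees of holomorphic quilts. Their moduli spaces have no boundary, because a disc bubble is allowed to leave the seam and move into the part of the curve that maps to the quotient.
\end{abstract}

\maketitle

\section{Motivation and main results}

\subsection{Quantum deformations of the Kirwan map}

Let $G$ be a compact connected Lie group with Lie algebra $\g$, acting on a symplectic manifold $(M,\omega)$ with momentum map $\mu$. We write $L:=\mu^{-1}(0)$ and make two standing assumptions.

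\medskip
\noindent\textbf{Hypothesis (H):} \emph{The map $\mu$ is proper, and the action on $L$ is free.}

\medskip
\noindent\textbf{Hypothesis (C):} \emph{There are an invariant compatible almost complex structure $J$, a proper invariant smooth function $f:M\to[0,\infty)$, and a number $c_0$, such that $\nabla^2f(v,v)+\nabla^2f(Jv,Jv)\geq0$ wherever $f\geq c_0$.}

\medskip
Hypothesis (C) is one of the two inequalities that define convexity at $\infty$ in \cite{Zi}. It holds for every closed $M$. By (H), the quotient $\BM:=L/G$ is a closed symplectic manifold. We denote by $\pi:L\to\BM$ the projection and by $\bar J$ the induced almost complex structure. Restriction to $L$ gives the Kirwan map
\[\kappa:H_G^*(M)\to H^*(\BM),\]
which is onto \cite{Ki}. Cohomology has rational coefficients throughout.

D.~A.~Salamon proposed to deform $\kappa$ into a map of quantum cohomology rings. F.~Ziltener formulated this as two conjectures \cite[Conjectures 1 and 2]{Zi}. The first asks for a surjective ring homomorphism in the semipositive case. The second, which follows a suggestion of C.~Woodward, asks in general for a morphism of cohomological field theories (CohFT's). We prove both.

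For $B\in H_2^G(M,\Z)$ we put
\[E(B):=\langle[\omega-\mu],B\rangle,\qquad c_1(B):=\langle c_1^G(M,\omega),B\rangle.\]
A \emph{Novikov series} is a sum $\sum_Ba_BQ^B$ that has only finitely many nonzero terms below each value of $E$. Its \emph{valuation} is the least value of $E$ that occurs. We denote by $\Lambda$, $V$ and $W$ the spaces of Novikov series with coefficients in $\Q$, $H_G^*(M)$ and $H^*(\BM)$.%
\footnote{For non-compact $M$, we let $V$ be the inverse limit of these spaces over the sublevel sets $\{f<c\}$. This ensures that the quantum product is defined even if $M$ has infinite topology. The limit contains the space of Novikov series. Our morphism factors through one sublevel set, and the surjectivity statements below also hold on that subspace.}
We write $V_+$ and $W_+$ for the series of even classes of positive valuation.

Genus zero Gromov--Witten invariants make $V$ and $W$ into CohFT algebras in the sense of \cite{NWZ}. Thus there are composition maps
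\[m_V^n:V^n\times H^*(\DM_{0,n+1})\to V,\qquad n\geq2,\]
and likewise for $W$. We abbreviate $m^n(\cdot):=m^n(\cdot\,;1)$. The big quantum product is
\[a\star_tb:=\sum_{k\geq0}\frac1{k!}\,m^{k+2}(a,b,t,\ldots,t).\]
A morphism of CohFT algebras is a sequence of maps $\psi^n:V^n\times H^*(X_n)\to W$, $n\geq0$, where $X_n$ is the moduli space of stable $n$-marked scaled lines. The axiom that it satisfies is recalled in Section \ref{sec:star}.

\begin{thm}[Quantum Kirwan morphism]\label{thm:main}
Assume (H) and (C). There exists a morphism of CohFT algebras $(\psi^n)_{n\geq0}$ from $V$ to $W$ such that the maps
\[\sigma^n:=\psi^n(\cdot\,;1)=\sum_B\sigma^n_BQ^B,\qquad\sigma^n_B:H_G^*(M)^{\otimes n}\to H^*(\BM),\]
have the following properties.
\begin{enui}
\item\label{main:0} We have $\sigma^1_0=\kappa$. All other maps $\sigma^n_B$ with $E(B)\leq0$ vanish.
\item\label{main:nov} Below each value of $E$ there are only finitely many classes $B$ such that $\sigma^n_B\neq0$ for some $n$. These classes are spherical, and $\sigma^n_B$ has degree $2-2n-2c_1(B)$.
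\item\label{main:surj} The map $\sigma:V_+\to W_+$, $\sigma(t):=\sum_n\sigma^n(t,\ldots,t)/n!$, is onto. For every $t\in V_+$ its derivative is a surjective ring homomorphism
\[D_t\sigma:(V,\star_t)\to(W,\star_{\sigma(t)}).\]
\end{enui}
\end{thm}

This is the second conjecture. By (\ref{main:surj}), the big quantum product of $\BM$ is determined by that of $V$ together with $\sigma$.

Let $N$ be the least positive value of $c_1$ on spherical classes. As in \cite{Zi}, we call $(M,\omega,\mu)$ \emph{semipositive} if $E=c\,c_1$ on spherical classes for some $c\in\R$, and $N\geq\frac12\dim\BM$ in the case $c<0$.

\begin{cor}[Small quantum cohomology]\label{cor:small}
Assume (H) and (C). Suppose that $(M,\omega,\mu)$ is semipositive or that $(M,\omega)$ is symplectically aspherical. Then there exists a surjective ring homomorphism
\[\phi=\sum_B\phi_BQ^B:(V,\star_0)\to(W,\star_0)\]
that satisfies the Novikov condition, such that $\phi_0=\kappa$, and $\phi_B=0$ if $B\neq0$ and $E(B)\leq0$.
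\end{cor}

The semipositive case is the first conjecture. In the aspherical case the product on $V$ is the cup product, and no condition on $c_1$ is needed.

Our second main result is algebraic and enters the proof of Theorem \ref{thm:main}. Nguyen, Woodward and Ziltener showed that a morphism of CohFT algebras induces a \emph{$\star$-morphism}, that is, a formal map whose derivatives are ring homomorphisms. They asked which $\star$-morphisms arise in this way \cite[end of Section 2]{NWZ}. The answer is that all do.

\begin{thm}[Extension of $\star$-morphisms]\label{thm:star}
Let $V$ and $W$ be CohFT algebras, with $W$ filtered and complete. Let $(\sigma^n)_{n\geq0}$ be a $\star$-morphism with $\sigma^0\in W_+$. Then there is a morphism of CohFT algebras $(\psi^n)$ such that $\psi^n(\cdot\,;1)=\sigma^n$.
\end{thm}

\subsection{Quilts, idea of the proof}

The program of \cite{Zi} is to count solutions over $\C$ of the vortex equations
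\[\bar\partial_{J,A}(u)=0,\qquad F_A+(\mu\circ u)\,\omega_\C=0.\]
In general this requires a virtual class on a space in which vortices degenerate adiabatically into spheres in $\BM$. We avoid that limit. Formally, let the area form $\omega_\C$ be $0$ on the upper half plane and $\infty$ on the lower one. A solution then consists of a holomorphic map to $M$ above the real line and a holomorphic map to $\BM$ below it, which match along the line. This is a \emph{quilt}. Folding it gives a disc in $M\times\BM$ with Lagrangian boundary condition.

Discs bubble in real codimension one. The main point of this article is that the resulting boundary can be closed up. Since $G$ acts freely on $L$, a disc bubble taken modulo $G$ is attached by a condition in $\BM$ alone. It can therefore also be attached below the seam. We give the bubble a complex position $p+is$. For $s>0$ it is glued in at $p$ with scale $s$, and for $s\leq0$ it stays attached at $p+is$.

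This produces compact moduli spaces without boundary, whose dimension is the one given by the index formula for vortices in \cite{Zi}. Only the usual gluing analysis is needed to study them. The homomorphism property then comes from the fact that the zero set of one explicit complex function is null-homologous.

\subsection{Remarks, related work, organization}

\begin{rmk}[Scope]
The conjectures assert the existence of a morphism, and this is what we prove. We do not show that it agrees with a count of vortices, or with Woodward's morphism in the projective case. We also do not relate it to the vortex invariants of closed surfaces. The analytic results that we quote are Gromov compactness and the gluing theorem for holomorphic discs and spheres (Theorem \ref{thm:glue}).
\end{rmk}

\subsubsection*{Quantum Kirwan maps}
R.~Gaio and D.~A.~Salamon \cite{GS} found a ring homomorphism for aspherical, equivariantly monotone $M$, under a bound on the degrees of generators. Ziltener \cite{Zi} established bubbling and Fredholm results for vortices over $\C$. Woodward \cite{Wo} constructed the morphism by algebraic geometry for projective varieties and vector spaces, also allowing orbifold quotients. In the symplectic category, G.~Xu \cite{Xu} constructed the ring homomorphism by counting vortices, for contractible and equivariantly monotone $M$. He states the general case as a conjecture.

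\subsubsection*{Lagrangian correspondences}
Quilts are due to K.~Wehrheim and C.~Woodward \cite{WW}. The idea of comparing $M$ and $\BM$ through the correspondence $L\subset M\times\BM$ appears in \cite{Fu,LLL,PT}. In particular, D.~Pomerleano and C.~Teleman \cite{PT} describe the quantum cohomology of $\BM$ for closed monotone $M$. Their statements beyond the monotone case are conditional on an equivariant Floer theory.

The closest precursor of our construction is the work of Y.~Xiao \cite{Xi}. For closed $M$, and assuming the existence of compatible equivariant Kuranishi structures and perturbations, it shows that disc bubbles on $L$ are cancelled by a bulk deformation from $\BM$, in the sense of \cite{FOOO1}. Our trees carry out this cancellation on the moduli spaces themselves, so that no chain level theory is needed. Trading a boundary node for an interior point resembles the point insertion technique of R.~Tessler and Y.~Zhao in open $r$-spin theory \cite{TZ}.

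Our virtual classes adapt the thickenings of J.~Pardon \cite{Pa} and the framed curves of \cite{AMS,HS}. The proof of Theorem \ref{thm:star} uses a weight argument of the kind used by B.~Totaro \cite{To}.

\subsubsection*{Organization}
Section \ref{sec:quilts} introduces stable quilts and proves compactness. In Section \ref{sec:count} we define $\sigma$ and show that it is a $\star$-morphism. Theorem \ref{thm:star} is proven in Section \ref{sec:star}, and Theorem \ref{thm:main} and Corollary \ref{cor:small} in Section \ref{sec:proofs}. The virtual classes are constructed in the appendix. Koszul signs for permutations of odd classes are understood throughout.

\section{Stable quilts}\label{sec:quilts}

\subsection{Domains}

Consider a connected nodal curve $C$ of genus zero with distinct smooth marked points: an \emph{output} $z_0$ and some \emph{inputs}. Its components $C_v$ form a tree whose root contains $z_0$. We denote by $\infty_v\in C_v$ the output if $v$ is the root, and otherwise the node that joins $v$ to its parent. The other special points of $C_v$ are called \emph{incoming}. Let
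\[\Gamma:=\{z\mapsto p+sz\mid p\in\R,\ s>0\}.\]

\begin{defi}[Domain]
A \emph{domain} is such a curve, together with a type $0$, $1$ or $\infty$ for each component, and a coordinate $C_v\setminus\{\infty_v\}\to\C$, given up to $\Gamma$, on each component of type $1$. The circle $\R\cup\{\infty\}$ in such a component is its \emph{seam}. Points above a seam or on a component of type $0$ are called \emph{upper}. Points below a seam or on a component of type $\infty$ are called \emph{lower}. We require that an incoming point carries
\begin{enui}
\item an input or a child of type $0$, if it is upper;
\item a child of type $1$, if it lies on a seam (we then speak of a \emph{seam node});
\item an input or a child of type $1$ or $\infty$, if it is lower.
\end{enui}
\end{defi}

The \emph{local model} at a domain is the following family. Choose on each component a coordinate $z_v$ with $\infty_v=\infty$, in the given class if $v$ has type $1$. The parameters are a position $\zeta\in\C$ for each incoming point, close to the original one, and a small number $q_v\in\C$ for each child $v$ of type $0$ or $\infty$. We move the inputs to their new positions and treat the children as follows. Here $z$ is the coordinate of the parent.
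\begin{itemize}
\item A child $v$ of type $0$ or $\infty$ stays attached at $\zeta$ if $q_v=0$. Otherwise it is merged into its parent by $z=\zeta+q_vz_v$.
\item A child of type $1$ at a lower point stays attached, at $\zeta$.
\item A child $v$ at a seam node has a position $\zeta=p_v+is_v$. It stays attached at $\zeta$ if $s_v\leq0$. If $s_v>0$, it is merged into its parent by $z=p_v+s_vz_v$.
\end{itemize}
The sets $\{s_v=0\}$ are the \emph{walls}. A choice of signs of the $s_v$ defines a closed \emph{orthant}. Over each orthant we have the usual plumbing family of curves with interior and boundary nodes. The local models therefore make the domains into a topological stack $\D$. Locally, $\D$ is the quotient of the parameter space by the group of coordinate changes on the components.

We orient $\Gamma$ by the complex coordinate $p+is$. The parameter spaces and the group of complex affine maps carry their complex orientations. All dimensions are even, and the quotient orientations of different local models agree. Indeed, if $v$ is merged into its parent, then the pair $(\zeta,q_v)$, or the number $p_v+is_v$, is an element of the group of coordinate changes of $v$. That group acts on it simply transitively, with an orientation preserving orbit map, and the quotient is the complex parameter space of the merged domain. Thus \emph{$\D$ is oriented and has no boundary.}

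\subsection{Stable quilts and compactness}

Let $C$ be a domain whose root has type $1$. For a component $v$ of type $1$, let $C_v^+$ be its closed upper half together with the trees of components of type $0$ attached to it. Define $C_v^-$ similarly, using the lower half and components of type $\infty$.

\begin{defi}[Stable quilt]
A \emph{quilt} on $C$ consists of a $J$-holomorphic map $u_v:C_v^+\to M$ and a $\bar J$-holomorphic map $\bar u_v:C_v^-\to\BM$ for each $v$ of type $1$, subject to two conditions. On the seam, $u_v$ takes values in $L$ and $\pi\circ u_v=\bar u_v$. If $v$ is not the root, then $\bar u_v(\infty_v)$ equals the value of the map to $\BM$ on the other branch of the node.

Two quilts are identified if they differ by an isomorphism of domains and a \emph{gauge transformation} $u_v\mapsto g_vu_v$, with one constant $g_v\in G$ for each $v$.

A \emph{ghost} is a component on which the maps are constant. A quilt is \emph{stable} if each ghost either has at least two incoming points, or has type $1$ and exactly one incoming point, which does not carry a child of type $1$.
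\end{defi}

The \emph{folded map} $z\mapsto(u_v(z),\bar u_v(\bar z))$ is a holomorphic disc in $(M\times\BM,J\oplus-\bar J)$. Its boundary lies on the Lagrangian $\{(x,\pi x)\mid x\in L\}$.

On a component of type $1$, glue the trivial $G$-bundle over the upper half to $\bar u_v^*L$ over the lower half, using $u_v$ on the seam. The resulting bundle has an equivariant map to $M$, and so defines a class in $H_2^G(M,\Z)$. The other components are spheres in $M$ or $\BM$ and also define such classes. The \emph{class} $B$ of the quilt is the sum over all components. It is spherical. Since $\mu$ vanishes on $L$, the total area of the quilt is $E(B)$.

We denote by $\K_n(B)$ the set of stable quilts of class $B$ with $n$ upper inputs and no lower ones. The set $\K'_n(B)$ is defined in the same way, with one additional lower input $x$.

A sequence of quilts \emph{converges} if its domains lie in the local model of the limit domain, with converging parameters, and if after gauge transformations the maps converge uniformly, and in $C^\infty$ away from the nodes. Where a seam node is smoothed, we use the unique gauge of the child in which the two maps to $M$ agree at the node. Within an orthant this is Gromov convergence.

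Stability is an open condition. To see this, note that if a ghost arises by merging, then all of its pieces are ghosts. The piece farthest from the root has at least two incoming points, unless it has type $1$ and a single incoming point. In the latter case it was attached at a seam node, and its parent has a second incoming point.

\begin{prop}[Compactness]\label{prop:cpt}
The spaces $\K_n(B)$ and $\K_n'(B)$ are compact and Hausdorff, and their points have finite automorphism groups. They are empty unless $B=0$ or $E(B)>0$. Below each value of $E$, only finitely many classes $B$ are represented by quilts.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:cpt}]
Holomorphic maps are harmonic. By (C), the function $f\circ u_v$ is therefore subharmonic where it exceeds $c_0$. By the maximum principle, all maps $u_v$ take values in the compact set $\{f\leq\max(c_0,\max_Lf)\}$. Gromov compactness for discs and spheres now shows that components other than ghosts have area at least some $\hbar>0$, and that those of bounded area represent finitely many classes. The last two assertions follow.

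Each leaf of the tree has positive area or carries an input. The child of a ghost with one incoming point, if there is one, has positive area or at least two incoming points. Hence the number of components is bounded in terms of $n$ and $E(B)$. Finiteness of the automorphism groups is immediate from stability.

Consider a sequence of quilts. We may assume that its tree and types are constant. For each $v$ of type $1$, fold $C_v^+\cup C_v^-$ into a stable disc, marking the inputs and the points that carry children of type $1$. A subsequence converges to a stable disc, and such limits are unique \cite[Theorem 1.1]{Liu}. We unfold the limits. Each tree of spheres in $M\times\BM$ gives a tree in $M$ and a tree in $\BM$, in which we collapse the unstable constant spheres.

The result is a stable quilt, except that it may contain ghosts whose only incoming point is lower and carries a child of type $1$. Such a ghost is not the root of its stable disc, since the terms of the sequence are stable. It is therefore attached at a seam node. We remove it and attach its child at that node. This gives a stable quilt. The sequence converges to it, and the parameter $s$ of that child tends to $0$ from below. Conversely, any limit in our sense determines the limits of the stable discs, by reversing these steps. Hence limits are unique. This proves Proposition \ref{prop:cpt}.
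\end{proof}

Evaluation at the output gives $\ev_0:\K_n(B)\to\BM$. On $\K'_n(B)$ we also have $\ev_x$, with values in $\BM$. For an upper input $z_i\in C_v^+$, let $P_i$ be the space of quilts in which we do not divide by $g_v$. This is a principal $G$-bundle in the orbifold sense. It is locally trivialized, also across the walls, by requiring the value of $u_v$ at a non-special point of the seam to lie in a slice of $L$. Evaluation at $z_i$ is an equivariant map $P_i\to M$. It induces
\[\ev_i^*:H_G^*(M)\to H^*(\K_n(B)).\]
Here and below we use \v Cech cohomology for moduli spaces.

\begin{xpl}[Constant quilts]\label{xpl:const}
We have $\K_n(0)=\BM\times\mathcal D_n$, where $\mathcal D_n$ is a closed manifold of dimension $2n-2$, and $\ev_i^*a=\ev_0^*\kappa(a)$. The space $\mathcal D_0$ is empty. The space $\mathcal D_1$ is one point, with the input at $i$. It is positively oriented, since the orbit map of $\Gamma$ at $i$ is $p+is$.

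The space $\K'_0(0)$ is also a copy of $\BM$, with the input $x$ at $-i$. Here the orbit map is $p-is$, so this copy is negatively oriented.
\end{xpl}

\section{Counting quilts}\label{sec:count}

\subsection{Virtual classes}

Embed $G$ in a unitary group, and let $EG_k$ be the highly connected Stiefel manifolds on which that group acts freely. Put $M_k:=(M\times EG_k)/G$. We consider the following moduli spaces $\M$:
\begin{enumerate}[(a)]
\item the spaces $\K_n(B)$ and $\K_n'(B)$;
\item the spaces of stable maps of genus zero to $\BM$;
\item the spaces of stable maps of genus zero to the fibers of $M_k\to EG_k/G$;
\item spaces obtained by attaching the output of one of these to an input of another, repeatedly, and their quotients by permutations of the attached pieces.
\end{enumerate}
In (b) and (c) all components have type $\infty$ and $0$, respectively. In (d) the new nodes are never smoothed, and the stack of domains is the oriented product of those of the pieces, divided by the permutations. At an upper input we attach a stable map to $M$, on which the gauge transformation of that input also acts.

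Each space has a proper evaluation map $\ev_0$ to $Y=\BM$ or $Y=M_k$. In case (c), properness follows from the maximum principle. A linear functional $\int_\M$ on $H_c^*(\M)$ therefore defines, by Poincar\'e duality, a map
\[(\ev_0)_!:H^*(\M)\to H^*(Y),\qquad\int_Yc\cup(\ev_0)_!\alpha=\int_\M\ev_0^*c\cup\alpha.\]

\begin{prop}[Virtual classes]\label{prop:vir}
There are functionals $\int_\M:H_c^*(\M)\to\Q$, concentrated in the expected dimension, with the properties below. For $\K_n(B)$ this dimension is
\begin{equation}\label{eq:dim}\dim\BM+2c_1(B)+2n-2.\end{equation}
In case (c), the maps $(\ev_0)_!$ are compatible as $k\to\infty$.
\begin{enui}
\item\label{vir:const} \textbf{(Constant maps)} If $B=0$, then $\int_\M$ is integration over the product of the target and the oriented manifold of stable domains.
\item\label{vir:div} \textbf{(Divisors)} Let $w$ be a continuous section of a complex line bundle $\mathcal N$ over $\D$. Suppose that in each local model $w$ is a product of distinct parameters $q_v$ and a nowhere vanishing section. Let $\widetilde\M$ be the space of points of $\M$ together with one of the nodes whose parameter occurs in this product. Then
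\[\int_\M\alpha\cup c_1(\mathcal N)=\int_{\widetilde\M}\alpha.\]
\item\label{vir:comp} \textbf{(Composition)} If $\M_{12}$ is obtained by attaching $\M_2$ to the input $y$ of $\M_1$, then
\[\int_{\M_{12}}\alpha_1\cup\alpha_2=\int_{\M_1}\alpha_1\cup\ev_y^*(\ev_0)_!\alpha_2.\]
If $y$ is upper, then $\alpha_2$ and $(\ev_0)_!\alpha_2$ are equivariant classes. Passing to the quotient by the permutations of $k$ pieces divides the integral by $k!$.
\item\label{vir:cancel} \textbf{(Cancellation)} If $(n,B)\neq(0,0)$, then
\[\int_{\K_n'(B)}\ev_0^*c\cup\ev_x^*c'\cup\prod_i\ev_i^*a_i=0.\]
\end{enui}
\end{prop}

The proof is given in the appendix. In cases (b) and (c), the composition maps of $W$ and $V$ are given by
\[m^n(a_1,\ldots,a_n;\beta)=\sum_BQ^B(\ev_0)_!\Big(\prod_i\ev_i^*a_i\cup\operatorname{ft}^*\beta\Big),\]
where $\operatorname{ft}$ is the forgetful map to $\DM_{0,n+1}$. These are the usual Gromov--Witten invariants (Remark \ref{rmk:usual}). Their splitting axiom follows from (\ref{vir:div}), applied to the pullback of a boundary divisor of $\DM_{0,n+1}$, together with (\ref{vir:comp}).

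\begin{defi}\label{defi:sigma}
Using the spaces $\K_n(B)$, we define
\[\sigma^n_B(a_1,\ldots,a_n):=(\ev_0)_!\Big(\prod_i\ev_i^*a_i\Big),\qquad\sigma^n:=\sum_B\sigma_B^nQ^B,\qquad\tau:=\sigma^0.\]
\end{defi}

By Proposition \ref{prop:cpt} and Example \ref{xpl:const}, these are Novikov series, and $\tau\in W_+$.

\subsection{The homomorphism property}

We shift the composition maps of $W$ by $\tau$:
\begin{equation}\label{eq:shift}
m_\tau^r(b_1,\ldots,b_r;\beta):=\sum_{k\geq0}\frac1{k!}\,m_W^{r+k}(b_1,\ldots,b_r,\tau,\ldots,\tau;\operatorname{ft}^*\beta).
\end{equation}
These again form a CohFT algebra, because the pullback of a boundary divisor is the sum over all ways of distributing the $k$ extra points.

Write $a_I:=(a_i)_{i\in I}$. The sequence $(\sigma^n)$ is a $\star$-morphism if, for all $n\geq2$,
\begin{equation}\label{eq:star}
\sum_{I\ni1,2}\sigma^{n-|I|+1}\big(m_V^{|I|}(a_I),a_{I^c}\big)=\sum_Pm_\tau^r\big(\sigma^{|I_1|}(a_{I_1}),\ldots,\sigma^{|I_r|}(a_{I_r})\big).
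\end{equation}
Here $P=\{I_1,\ldots,I_r\}$ runs over the partitions of $\{1,\ldots,n\}$ into nonempty blocks that separate $1$ from $2$. The identities (\ref{eq:star}) are the Taylor coefficients in $t$ of
\begin{equation}\label{eq:hom}
D_t\sigma(a_1\star_ta_2)=D_t\sigma(a_1)\star_{\sigma(t)}D_t\sigma(a_2).
\end{equation}

\begin{prop}\label{prop:star}
The maps of Definition \ref{defi:sigma} satisfy (\ref{eq:star}).
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:star}]
Given a domain with at least two upper inputs, let $v_1$ be the component at which the paths from the inputs $1$ and $2$ to the root meet. Let $y_1\neq y_2$ be the coordinates of the incoming points of $v_1$ through which these paths enter. We define
\[w:=\frac{y_1-y_2}{|y_1-y_2|+|\IM(y_1+y_2)|}\]
if $v_1$ has type $1$, and $w:=0$ otherwise. This expression is invariant under $\Gamma$, so $w$ is a function on $\D$.

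We check the hypothesis of Proposition \ref{prop:vir}(\ref{vir:div}). Suppose first that $v_1$ has type $1$. In the local model, the points $y_1$ and $y_2$ depend continuously on the parameters, also across the walls. If $v_1$ is merged into its parent, they change by an element of $\Gamma$. Hence $w$ is continuous and does not vanish.

Suppose now that $v_1$ has type $0$ or $\infty$. Let $v_1,\ldots,v_l$ be the chain of components from $v_1$ towards the root, stopping before the first component of type $1$. Then $v_l$ is attached at a point $\zeta$ with $\IM\zeta\neq0$. If some $q_{v_j}$ vanishes, then $w=0$. Otherwise the numerator of $w$ is $q_{v_1}\cdots q_{v_l}$ times the difference of the two positions on $v_1$, and the denominator is close to $2|\IM\zeta|$. So $w$ is $q_{v_1}\cdots q_{v_l}$ times a continuous function without zeros.

The line bundle is trivial, so we obtain
\begin{equation}\label{eq:zero}\int_{\widetilde\K}\ev_0^*c\cup\prod_i\ev_i^*a_i=0,\qquad\forall c\in H^*(\BM).\end{equation}
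Here $\widetilde\K$ consists of the quilts in $\K_n(B)$ together with one of the components $v=v_j$. We cut the quilt at $\infty_v$, and replace the node by an input on the piece that contains the root. By the definition of stability, this piece is stable. The space $\widetilde\K$ splits into two parts according to the type of $v$.

If $v$ has type $0$, the other piece is an arbitrary stable map to $M$ whose set $I$ of inputs contains $1$ and $2$. By Proposition \ref{prop:vir}(\ref{vir:comp}), and after summing over $B$, this part contributes the left hand side of (\ref{eq:star}).

If $v$ has type $\infty$, the piece that contains the root lies in some $\K'_{n'}(B')$. The other piece is an arbitrary stable map to $\BM$, with a stable quilt attached at each of its inputs, such that $1$ and $2$ lie on different quilts. We apply (\ref{vir:comp}) at all these nodes. By (\ref{vir:cancel}), only the terms with $(n',B')=(0,0)$ survive. By Example \ref{xpl:const}, the space $\K_0'(0)$ contributes a factor $-1$. The attached quilts that carry inputs determine a partition $P$. If there are $k$ further quilts, they are unordered and contribute $k$ copies of $\tau$ and a factor $1/k!$. So this part contributes minus the right hand side of (\ref{eq:star}).

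Hence (\ref{eq:zero}) implies (\ref{eq:star}). This proves Proposition \ref{prop:star}.
\end{proof}

\section{From $\star$-morphisms to morphisms of CohFT algebras}\label{sec:star}

We recall some facts from \cite{MW} and \cite[Section 2]{NWZ}. For $n\geq1$, the space $X_n$ is a projective variety of dimension $n-1$, in general singular. It compactifies the space of $n$ distinct points $z_1,\ldots,z_n\in\C$ modulo translations.

Its strata $S_T$ are indexed by rooted trees $T$ with leaves $1,\ldots,n$. Each path from a leaf to the root passes through vertices of type $0$, then one vertex of type $1$, and then vertices of type $\infty$. The stratum is a product over the vertices. A vertex with $k$ incoming edges contributes the configurations of $k$ points in $\C$. They are taken modulo translations for type $1$, with $k\geq1$, and modulo affine maps otherwise, with $k\geq2$. The closure of $S_T$ is the birational image, under a map $\iota_T$, of the corresponding product $X_T$ of spaces $X_k$ and $\DM_{0,k+1}$.

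The boundary divisors are
\[D_I\cong\DM_{0,|I|+1}\times X_{n-|I|+1},\qquad D_P\cong\DM_{0,r+1}\times\prod_{j=1}^rX_{|I_j|},\]
for subsets $I$ with $|I|\geq2$ and partitions $P$ into $r\geq2$ blocks. Furthermore,
\begin{equation}\label{eq:div}\operatorname{div}(z_1-z_2)=\sum_{I\ni1,2}D_I-\sum_{P\text{ separates }1,2}D_P.\end{equation}

The splitting axiom of a CohFT algebra says that multiplying $\beta$ in $m^n(a;\beta)$ by the class of a boundary divisor gives the corresponding composite of two maps $m^k$, evaluated on the K\"unneth components of the restriction of $\beta$. A \emph{morphism} is a sequence of symmetric multilinear maps $\psi^n$, with $\tau:=\psi^0$, that satisfies the following condition. If $\sum n_ID_I+\sum n_PD_P$ is a Cartier divisor with class $\delta\in H^2(X_n)$, then
\begin{align}\label{eq:axiom}
\psi^n(a;\beta\cup\delta)={}&\sum_In_I\,\psi^{n-|I|+1}\big(m_V^{|I|}(a_I;\cdot),a_{I^c};\cdot\big)(\iota_I^*\beta)\\
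\nonumber&+\sum_Pn_P\,m_\tau^r\big(\psi^{|I_1|}(a_{I_1};\cdot),\ldots,\psi^{|I_r|}(a_{I_r};\cdot);\cdot\big)(\iota_P^*\beta).
\end{align}
The dots indicate the insertion of K\"unneth components, and $m_\tau$ is as in (\ref{eq:shift}).

\begin{lemma}\label{le:weights}
Let $A\subseteq H_*(X_n,\Q)$ be the span of the classes $[\overline{S_T}]$.
\begin{enui}
\item\label{w:span} For every $\beta\in H^*(X_n)$ we have $\beta\cap[X_n]\in A$.
\item\label{w:rel} The linear relations between the classes $[\overline{S_T}]$ are spanned by the cycles $(\iota_T)_*\operatorname{div}(g)$. Here $g$ is a function $z_i-z_j$ at a vertex of $T$ of type $1$, or a function $(z_i-z_j)/(z_i-z_l)$ at another vertex.
\end{enui}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:weights}]
We use the weight filtration on Borel--Moore homology, and the fact that the exact sequence of a closed subvariety is strictly compatible with it \cite{PS}.

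A stratum $S$ of dimension $d$ is the complement of an arrangement of affine hyperplanes in $\C^d$. Hence $H^1(S)$ is spanned by the classes of the forms $dg/g$, with $g$ as in (\ref{w:rel}), and it generates the ring $H^*(S)$ \cite{Br}. So $H^j(S)$ is pure of weight $2j$. By Poincar\'e duality, $H_m^{BM}(S)$ is pure of weight $2d-2m$.

Write $X:=X_n$, and let $X^k$ be the union of the strata of dimension at most $k$. By induction over the strata, all weights of $H_m^{BM}(X\setminus X^k)$ are at least $2k+2-2m$.

We prove (\ref{w:span}). Let $\beta\cap[X]$ have degree $m$. It is the pushforward of a class on a resolution of $X$, so it lies in the part of weight $\leq-m$. Put $k:=\lfloor m/2\rfloor$. The weights of $H_m^{BM}(X\setminus X^k)$ exceed $-m$, so the class comes from $H_m(X^k)$. This group vanishes if $m$ is odd. If $m$ is even, it has the closures of the strata of dimension $k$ as a basis.

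We prove (\ref{w:rel}). The relations in degree $2k$ form the image of
\[\partial:H^{BM}_{2k+1}(X\setminus X^k)\to H_{2k}(X^k).\]
The target is pure of weight $-2k$. By strictness, it suffices to apply $\partial$ to classes of weight $\leq-2k$. The weights of $H^{BM}_{2k+1}(X\setminus X^{k+1})$ are at least $2-2k$. Hence these classes come from the groups $H^{BM}_{2k+1}(S)\cong H^1(S)$ with $\dim S=k+1$. On these groups $\partial$ is the residue map, which sends the class of $dg/(2\pi ig)$ to the divisor of $g$, up to a fixed sign. This proves Lemma \ref{le:weights}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:star}]
For a tree $T$ as above, let $\Phi(T):V^n\to W$ be the composite along $T$ of the maps $m_V^k$, $\sigma^k$ and $m_\tau^k$, placed at the vertices of type $0$, $1$ and $\infty$.

Consider first a stratum of $\DM_{0,k+1}$. It is a transverse intersection of boundary divisors. By the splitting axiom, $m_V^k(\cdot\,;\beta)$ is the composite along its tree when $\beta$ is dual to its closure. The same holds for $m^k_\tau$. In particular, these composites satisfy all linear relations that hold between the classes of strata. These classes span the homology of $\DM_{0,k+1}$ \cite{Ke}.

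We claim that $\Phi$ descends to a linear map on $A$. By Lemma \ref{le:weights}(\ref{w:rel}), it suffices to consider a relation that is obtained by replacing one vertex of a tree by the divisor of a function $g$. At a vertex of type $0$ or $\infty$, $\Phi$ annihilates this relation by the previous paragraph. At a vertex of type $1$, the relation is (\ref{eq:div}) up to relabelling, and $\Phi$ annihilates it by (\ref{eq:star}). This proves the claim.

By Lemma \ref{le:weights}(\ref{w:span}), we may now define
\[\psi^0:=\tau,\qquad\psi^n(\cdot\,;\beta):=\Phi(\beta\cap[X_n]),\quad n\geq1.\]
These maps are symmetric, and $\psi^n(\cdot\,;1)=\sigma^n$. For a Cartier divisor $\sum n_TD_T$ with class $\delta$, we have
\[(\beta\cup\delta)\cap[X_n]=\sum_Tn_T\,(\iota_T)_*\big(\iota_T^*\beta\cap[X_T]\big).\]
Decompose $\iota_T^*\beta$ into K\"unneth components. On each factor of $X_T$, write the cap product with the fundamental class as a combination of strata. The map $\iota_T$ sends a product of strata to the stratum of the grafted tree, and $\Phi$ of a grafted tree is the composite of its parts. So applying $\Phi$ gives (\ref{eq:axiom}). This proves Theorem \ref{thm:star}.
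\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:star} and Theorem \ref{thm:star}, the maps $\sigma^n$ extend to a morphism of CohFT algebras.

Statement (\ref{main:0}) follows from Propositions \ref{prop:cpt} and \ref{prop:vir}(\ref{vir:const}) and Example \ref{xpl:const}. Here $\sigma_0^n=0$ for $n\geq2$, because the integrand is pulled back from $\BM$ and $\dim\mathcal D_n>0$. Statement (\ref{main:nov}) follows from Proposition \ref{prop:cpt} and (\ref{eq:dim}).

We prove (\ref{main:surj}). The derivative is a ring homomorphism by (\ref{eq:hom}). Choose a degree preserving linear right inverse $R$ of $\kappa$. By (\ref{main:0}) and (\ref{main:nov}), there is a number $\hbar>0$ such that every nonzero $\sigma^n_B$ other than $\kappa$ has $E(B)\geq\hbar$. Hence the map $y\mapsto\sigma(Ry)-y$ on $W_+$ raises the valuation of differences by at least $\hbar$. By the contraction principle, $\sigma\circ R$ is a bijection of $W_+$. In the same way, $D_t\sigma\circ R-\operatorname{id}$ raises valuations by at least $\hbar$, so $D_t\sigma\circ R$ is invertible. This proves Theorem \ref{thm:main}.
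\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:small}]
Assume semipositivity. If $\sigma_B^0\neq0$, then $B$ is spherical, $c\,c_1(B)=E(B)>0$, and $\sigma^0_B$ has degree $2-2c_1(B)$. If $c>0$, this degree is at most $0$. If $c<0$, then $c_1(B)\leq-N$, so the degree exceeds $\dim\BM$. In every case $\tau$ is a multiple of $1$. By the fundamental class axiom \cite{Hi} we have $\star_\tau=\star_0$ on $W$. We take $\phi:=D_0\sigma=\sigma^1$.

Assume asphericity. Then all holomorphic spheres in $M$ are constant, so $\star_t$ is the cup product for every $t$. By Theorem \ref{thm:main}(\ref{main:surj}) there is $t\in V_+$ with $\sigma(t)=0$. We take $\phi:=D_t\sigma$.

In both cases the stated properties follow from Theorem \ref{thm:main}. This proves Corollary \ref{cor:small}.
\end{proof}

\appendix

\section{Construction of the virtual classes}

In this appendix we prove Proposition \ref{prop:vir}. Let $\M$ be one of the spaces (a)--(d), and $\D$ its stack of domains. We write $u$ for the collection of all maps on a domain.

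\subsection{Orientations}

The linearized operator $D$ of a quilt with fixed domain acts on $W^{1,p}$-sections $\xi$ of $u_v^*TM$ and $\bar\xi$ of $\bar u_v^*T\BM$, where $p>2$. Along $L$ there is a complex splitting $TM=\pi^*T\BM\oplus\g^\C$. On a seam we accordingly write $\xi=(h,\eta_+)$. The boundary conditions are $h=\bar\xi$ and $\eta_+\in\g$. We require $\xi$ to be continuous on each $C_v^+$, and $\bar\xi$ to be continuous at all nodes where it is defined on both branches. We fix the gauge by the conditions $\eta_+(\infty_v)=0$.

\begin{lemma}\label{le:or}
The operator $D$ has index $\dim\BM+2c_1(B)$. Its determinant line has a canonical orientation, which is continuous in families, including across the walls. It is compatible with fiber products at nodes, where stable maps carry their complex orientations. For a constant quilt, $D$ is onto and its kernel is a tangent space of $\BM$ with the complex orientation.
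\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:or}]
On each $C_v^-$ we add an unknown $\eta_-:C_v^-\to\g^\C$ and the operator $\bar\partial$. We require that $\eta_-\in\g$ on the seam and $\eta_-(\infty_v)=0$. This problem is invertible, so the determinant line does not change.

For $r\in[0,1]$, we replace the conditions $\eta_\pm\in\g$ by
\[\eta_++\overline{\eta_-}\in\g,\qquad\eta_+-\overline{\eta_-}\in e^{i\pi r/2}\g.\]
After folding, these conditions are totally real. We therefore obtain a path of Fredholm operators that starts at the given one. At $r=1$ the conditions say that $\eta_+=\eta_-$. The operator is then a real Cauchy--Riemann operator on a complex vector bundle over each closed component, with complex linear conditions at the special points. We deform it linearly to its complex linear part, and use the complex orientation. For a constant quilt, the $\g^\C$-part is invertible along the whole path.

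The bundle at $r=1$ differs from the pullback of the equivariant tangent bundle in one respect. Over the lower halves, $\g^\C$ replaces the complexified adjoint bundle. The latter has a canonically trivial determinant, since $G$ is compact and connected. So the total degree is $c_1(B)$, and Riemann--Roch gives the index.

Linear gluing and fiber products can be carried out along the whole homotopy, and at its end they are complex linear. This proves the assertions within each orthant.

It remains to compare the two sides of a wall $s_v=0$. From the side $s_v\leq0$, the condition at the node is $\eta_\pm(\infty_v)=0$. From the side $s_v\geq0$, the child has no gauge of its own, and the condition is that $\eta_\pm(\infty_v)$ equals the value $\eta_\pm(p_v)$ on the parent. We interpolate by
\[\eta_\pm(\infty_v)=\rho\,\eta_\pm(p_v),\qquad\rho\in[0,1].\]
This gives a family of Fredholm operators over the square of pairs $(r,\rho)$. Along $r=0$, the family is trivialized by adding an infinitesimal gauge transformation and a constant $\eta_-$ on the child. This trivialization is the identification between the two descriptions of the tangent space on the wall. Along $r=1$, the conditions are complex linear for all $\rho$. Hence the two orientations agree. This proves Lemma \ref{le:or}.
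\end{proof}

\subsection{Bases}

A \emph{base} is a Hausdorff topological manifold $\B$, smooth on each orthant, with a family of domains $C_b$ whose classifying map $\B\to\D$ is a submersion with oriented fibers of even dimension. A base inherits an orientation. In case (c) we multiply it by $EG_k/G$.

Bases are obtained as follows. Fix $d\geq0$ and $l>d$. A \emph{weighting} of a domain assigns nonnegative integers with sum $d$ to its components, such that those of weight $0$ satisfy the stability condition for ghosts. There is a line bundle $\mathcal L\to C$ with these degrees and a trivialization at $z_0$, and it is unique up to unique isomorphism. Let $\B_{d,l}$ be the set of isomorphism classes of weighted domains with $l$ sections that span $H^0(C,\mathcal L)\cong\C^{d+1}$.

\begin{lemma}\label{le:base}
The space $\B_{d,l}$ is a base.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:base}]
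We have $H^1(C,\mathcal L)=0$. So over each local model the spanning tuples form an open subset of a complex vector bundle.

The sections define a map $C\to\C P^{l-1}$. It embeds the components of positive weight, with distinct images. An automorphism that fixes the sections is therefore trivial on these components. Every leaf of the tree has positive weight or carries an input, so the automorphism preserves each component. By stability it is the identity.

We obtain charts by normalizing the coordinate of each component. For this we prescribe positions of incoming points, or of simple zeros of suitable linear combinations of the sections. The parameters $q_v$ and $s_v$ are among the coordinates of these charts. Finally, $\B_{d,l}$ is a $\C^*$-bundle over an open subset of a moduli space for the target $\C P^{l-1}$ and the trivial group. It is thus Hausdorff by Proposition \ref{prop:cpt}. This proves Lemma \ref{le:base}.
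\end{proof}

\subsection{Thickenings}

Let $\B$ be a base, and let $Z$ be an open subset of the space of pairs $(b,u)$, where $u$ is a point of $\M$ with domain $C_b$.

A \emph{perturbation} is a finite dimensional complex vector space $F$ together with inhomogeneous terms $\lambda(e)$ that depend real linearly on $e\in F$. It is a finite sum of terms of the following kind. Each term is supported over a small open subset of $\B$, and in a small disc that avoids the seams and the special points. On the lower part of the curve it has the form $\nu(b,z,\bar u_v(z))$. On $C_v^+$ it has the form
\[\nu\big(b,z,u_v(z),u_v(y(b))\big).\]
Here $y(b)$ is a non-special point on the seam of $v$, and $\nu$ is $G$-equivariant in its last two arguments. The functions $\nu$ and $y$ are continuous, and smooth on each orthant. In case (c) the point of $EG_k$ takes the place of $u_v(y(b))$.

We consider the solutions $(b,u,e)$ of
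\begin{equation}\label{eq:thick}\bar\partial u+\lambda(e)=0,\end{equation}
with the seam and matching conditions, modulo gauge transformations. A solution is \emph{regular} if the linearization with respect to $(u,e)$ is onto.

\begin{thm}[Gluing]\label{thm:glue}
Let $(b_0,u_0,e_0)$ be a regular solution. Let $\ell$ be a smooth gauge invariant function of $e$ and of the values of $u$ at finitely many non-nodal points. Assume that its differential maps the kernel of the linearization isomorphically to $\R^m$. Then, over each orthant $O$ near $b_0$, the map $(b,\ell)$ is a local homeomorphism at $(b_0,u_0,e_0)$ from the space of solutions to $O\times\R^m$. Nearby solutions are regular, $\ell$ is a local diffeomorphism on each fiber, and the resulting identification of orientations is the one given by linear gluing.
\end{thm}

This is the standard gluing theorem. See \cite[Appendix B]{Pa} for interior nodes and \cite{FOOO2,HH} for boundary nodes. These references treat a single target. Their proofs use the form of the equation on the necks, and elsewhere only elliptic estimates, so they apply here for the following reasons. Each interior neck lies in $M$ or in $\BM$. The neck at a seam node folds into a strip in $M\times\BM$, as in \cite{Ma}. The perturbation vanishes on all necks. A node that is not smoothed, including a seam node on the side $s_v\leq0$, only imposes a finite dimensional matching condition. So does the dependence on $u_v(y)$, once this value is treated as an additional unknown in $L$.

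We can use the same function $\ell$ on all orthants. The local homeomorphisms then agree on the walls and fit together. Hence \emph{the space of regular solutions is a topological manifold without boundary, and its projection to $\B$ is a submersion.} It is oriented by Lemma \ref{le:or} and the complex orientation of $F$. Its dimension is $\dim\B+\operatorname{ind}D+\dim F$.

Let $Z'\subseteq Z$ be open and relatively compact. Smooth forms that are supported away from the seams and special points are dense in $L^p$. Since $G$ acts freely on $L$, each such form along a given map is the value of a perturbation. By compactness, there is a perturbation for which all points of $\overline{Z'}$ are regular. We may also arrange that the linearization remains onto when restricted to sections that vanish at $z_0$. Then $\ev_0$ is a submersion, as we see by including it in $\ell$.

A \emph{thickening} of $Z'$ is an open set $\T$ of regular solutions whose intersection with $\{e=0\}$ is $Z'$. The Thom class of $F$ pulls back to a class $\operatorname{Th}$ on $\T$ with support in $Z'$. We define
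\[\int_Z\gamma:=\int_\T\gamma\cup\operatorname{Th},\qquad\gamma\in H^*_c(Z').\]
This does not change if we shrink $\T$ or enlarge $Z'$. It also does not depend on the perturbation. Indeed, given two perturbations, form the thickening for $F\oplus F'$. By Theorem \ref{thm:glue}, its projection to $F'$ is a submersion near $Z'$, and the zero set of this projection is the thickening for $F$. The same holds with $F$ and $F'$ exchanged. We thus obtain a functional $\int_Z$ on $H_c^*(Z)$.

\subsection{Definition of the virtual class}

Let $\M'\subseteq\M$ be open and relatively compact. We take $\M'=\M$ if $\M$ is compact. A \emph{rigidification} of $\M'$ is a triple $(\B,Z,\theta)$, where $Z$ is as above and lies over $\M'$, and $\theta$ is a cohomology class on $Z$. We require that $\theta$ has proper support over $\M'$, and integral $1$ over each fiber of the submersion of orbispaces $Z\to\M'$. We define
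\begin{equation}\label{eq:def}\int_\M\alpha:=\int_Z\alpha\cup\theta,\qquad\alpha\in H_c^*(\M').\end{equation}

\begin{lemma}\label{le:rig}
Rigidifications exist, and (\ref{eq:def}) does not depend on the choice of one.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:rig}]
Near $\overline{\M'}$, only finitely many classes occur on components other than ghosts. By approximating and rescaling $E$, we find an integer valued homomorphism on the group they generate that is positive on each of them. It assigns a weighting to the domain of each point of $\overline{\M'}$. The total weight $d$ is locally constant, and we may treat its values separately.

Take $\B:=\B_{d,l}$, and let $Z$ consist of the pairs with these weightings. Then $Z$ is the complement of a closed set $\Delta$ in the total space of the vector orbibundle $H^0(C,\mathcal L)^{\oplus l}$. In each fiber, $\Delta$ has complex codimension $l-d$. The compact space $\overline{\M'}$ has finite cohomological dimension, as a thickening for any fixed $l$ shows. For large $l$, the compactly supported cohomology of $\Delta$ over $\overline{\M'}$ therefore vanishes in the degree of the Thom class. So the Thom class comes from a class $\theta$ on $Z$, as required.

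Given two rigidifications, let $\B''$ be the space of triples consisting of $b\in\B$, $b'\in\B'$, and an isomorphism $C_b\cong C_{b'}$. This is a base, and it submerses onto $\B$ and $\B'$. Let $Z''$ be the corresponding fiber product of $Z$ and $Z'$ over $\M'$. The pullback of a thickening $\T$ from $\B$ is a thickening $\T''$ over $\B''$, and $\T''\to\T$ is a submersion. Integration along its fibers gives
\[\int_{Z''}\alpha\cup\theta\cup\theta'=\int_Z\alpha\cup\theta.\]
The left hand side is symmetric in the two rigidifications. This proves Lemma \ref{le:rig}.
\end{proof}

Letting $\M'$ grow, we obtain $\int_\M$. For quilts with $n$ inputs the stack $\D$ has dimension $2n-2$. Formula (\ref{eq:dim}) therefore follows from Lemma \ref{le:or}.

\begin{rmk}[Comparison]\label{rmk:usual}
In cases (b) and (c) this is the virtual class of the global Kuranishi charts of \cite{AMS,HS,Hi}. Those charts are thickenings over spaces of framed curves, equivariant under a compact group of changes of framing, together with an equation that makes the framing unitary. A finite dimensional Borel construction for that group turns the space of framed curves into a base. The Thom class of the unitarity equation, times a class of integral $1$ on the fibers of the Borel construction, serves as $\theta$. The independence arguments above are unchanged if $F$ is a vector bundle over the base, as it is there.
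\end{rmk}

\subsection{Proof of Proposition \ref{prop:vir}}

\textbf{Statement (\ref{vir:const})} follows by taking the manifold of stable domains as the base, with $F=0$ and $\theta=1$, and using Lemma \ref{le:or}.

\medskip
We prove \textbf{statement (\ref{vir:div})}. Choose a rigidification and a thickening $\T$. Since $\T$ submerses onto the base, the zero set $\T_0$ of $w$ in $\T$ is locally a union of coordinate subspaces $\{q_v=0\}$. Its normalization $\widetilde\T$ is a thickening for $\widetilde\M$, with the restricted perturbation and the restricted class $\theta$. The orientation that $\widetilde\T$ receives from the complex coordinate $q_v$ is the product orientation. This follows from the definition of the orientation of $\D$ and from Lemma \ref{le:or}.

The section $w$ lifts $c_1(\mathcal N)$ to a class with support in $\T_0$. The cap product of this class with $[\T]$ lies in the top Borel--Moore homology of $\T_0$, so it is determined at the points where exactly one of the relevant $q_v$ vanishes. There $w$ has local degree $1$. Hence the cap product is the image of $[\widetilde\T]$. Evaluating $\alpha\cup\theta\cup\operatorname{Th}$ on it gives (\ref{vir:div}).

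\medskip
We prove \textbf{statement (\ref{vir:comp})}. Suppose first that $\ev_y$ takes values in the manifold $Y$. This is the case if $y$ is lower, or if $\M_1$ is of kind (c). Choose rigidifications and thickenings $\T_1$ and $\T_2$ such that $\ev_0:\T_2\to Y$ is a submersion. Then $(\ev_0)_!\alpha_2$ is the integral of $\alpha_2\cup\theta_2\cup\operatorname{Th}_2$ along the fibers of this submersion.

The product of the bases, with the class $\theta_1\cup\theta_2$, is a rigidification of $\M_{12}$. (In case (c) the product is taken over $EG_k/G$.) The space $\T_1\times_Y\T_2$ is a thickening for it, with the correct orientation by Lemma \ref{le:or}. The formula follows because integration along fibers commutes with base change. Base change along $M_k\to M_{k+1}$ likewise gives the compatibility as $k\to\infty$.

Now let $y$ be an upper input of a quilt. For $\M=\M_1$ and $\M=\M_{12}$, consider the bundle
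\[\M^E:=(P_y\times EG_k)/G\to\M.\]
Its points are quilts with an additional point $\epsilon\in EG_k$, on which the gauge transformation at $y$ acts. The construction of the virtual class applies to $\M^E$, where the perturbations may also depend on $\epsilon$.

For large $k$ there is a class $\theta^E$ on $\M_1^E$ with fiber integral $1$. This follows from the Leray spectral sequence, since $EG_k$ is closed, oriented and highly connected, and $\M_1$ has finite cohomological dimension. Using perturbations that do not depend on $\epsilon$, we see that
\[\int_{\M^E}\alpha\cup\theta^E=\int_\M\alpha\]
in both cases. Now $\ev_y$ maps $\M_1^E$ to $M_k$, and $\M_{12}^E=\M_1^E\times_{M_k}\M_2$, where $\M_2$ is of kind (c). So the previous argument applies.

Finally, ordering $k$ attached pieces replaces the base and the thickening by coverings of degree $k!$. This proves (\ref{vir:comp}).

\medskip
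We prove \textbf{statement (\ref{vir:cancel})}. A \emph{shell} is a component of type $1$ and weight $0$ whose only incoming point is $x$. Since $(n,B)\neq(0,0)$, the root is not a shell. We define an involution $\iota$ on weighted domains as follows.
\begin{itemize}
\item If $x$ does not lie on a shell, we replace $x$ by a shell attached at the same point.
\item If $x$ lies on a shell that is attached at a lower point, we replace the shell by $x$.
\item If $x$ lies on a shell that is attached at a seam node, we do nothing.
\end{itemize}
In the first case, the component that carried $x$ has positive weight or a second incoming point, so the result is stable. In the second case the same holds for the parent of the shell, by stability, so the parent does not become a shell. Hence $\iota$ is an involution.

In the third case, choose the coordinate on the shell so that $x=-i$, and let $p+is$ be the position of the shell in the local model. For $s>0$ the input $x$ lies on the parent at $p-is$. For $s<0$ the shell is attached at $p+is$. So $\iota$ is given by $s\mapsto-s$, and it is continuous.

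Adding a shell does not change $H^0(C,\mathcal L)$. Hence $\iota$ acts on $\B_{d,l}$ and on $Z$. It reverses the orientation of $\B_{d,l}$, because a shell is a negatively oriented point (Example \ref{xpl:const}).

On a shell, the linearized operator is invertible when restricted to sections that vanish at its node. We can therefore choose the perturbation to be supported away from the shells. Replacing it by its sum with its image under $\iota$, we make it invariant, where $\iota$ exchanges the two complex summands of $F$. A solution of (\ref{eq:thick}) near $Z$ is constant on a shell. So $\iota$ acts on a suitable thickening $\T$ and preserves $\operatorname{Th}$. By the last two assertions of Lemma \ref{le:or}, it preserves the orientations of the fibers of $\T\to\B_{d,l}$. Thus it reverses the orientation of $\T$.

The involution commutes with $\ev_0$ and $\ev_x$, and it lifts to the bundles $P_i$, commuting with their maps to $M$. So the integrand $\alpha$ in (\ref{vir:cancel}) is invariant. Replacing $\theta$ by $\frac12(\theta+\iota^*\theta)$, we obtain
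\[\int_\T\alpha\cup\theta\cup\operatorname{Th}=-\int_\T\alpha\cup\theta\cup\operatorname{Th}.\]
This proves (\ref{vir:cancel}) and completes the proof of Proposition \ref{prop:vir}.\qed

\begin{thebibliography}{FOOO2}

\bibitem[AMS]{AMS} M.~Abouzaid, M.~McLean and I.~Smith, \emph{Gromov--Witten invariants in complex-oriented generalised cohomology theories}, arXiv:2307.01883.

\bibitem[Br]{Br} E.~Brieskorn, \emph{Sur les groupes de tresses}, S\'eminaire Bourbaki, Exp.~401, Lecture Notes in Math.~\textbf{317}, Springer, 1973, 21--44.

\bibitem[Fu]{Fu} K.~Fukaya, \emph{Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor}, arXiv:1706.02131.

\bibitem[FOOO1]{FOOO1} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian Intersection Floer Theory: Anomaly and Obstruction}, AMS/IP Stud.~Adv.~Math.~\textbf{46}, 2009.

\bibitem[FOOO2]{FOOO2} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Exponential decay estimates and smoothness of the moduli space of pseudoholomorphic curves}, arXiv:1603.07026.

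\bibitem[GS]{GS} A.~R.~Gaio and D.~A.~Salamon, \emph{Gromov--Witten invariants of symplectic quotients and adiabatic limits}, J.~Symplectic Geom.~\textbf{3} (2005), 55--159.

\bibitem[Hi]{Hi} A.~Hirschi, \emph{Properties of Gromov--Witten invariants defined via global Kuranishi charts}, arXiv:2312.03625.

\bibitem[HH]{HH} A.~Hirschi and K.~Hugtenburg, \emph{Open-closed Deligne--Mumford field theories: geometric foundations}, arXiv:2501.04687.

\bibitem[HS]{HS} A.~Hirschi and M.~Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, arXiv:2212.11797.

\bibitem[Ke]{Ke} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans.~Amer.~Math.~Soc.~\textbf{330} (1992), 545--574.

\bibitem[Ki]{Ki} F.~Kirwan, \emph{Cohomology of Quotients in Symplectic and Algebraic Geometry}, Mathematical Notes \textbf{31}, Princeton University Press, 1984.

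\bibitem[LLL]{LLL} S.-C.~Lau, N.~C.~Leung and Y.-L.~L.~Li, \emph{Equivariant Lagrangian correspondence and a conjecture of Teleman}, arXiv:2312.13926.

\bibitem[Liu]{Liu} C.-C.~M.~Liu, \emph{Moduli of $J$-holomorphic curves with Lagrangian boundary conditions and open Gromov--Witten invariants for an $S^1$-equivariant pair}, J.~Iranian Math.~Soc.~\textbf{1} (2020), 5--95.

\bibitem[Ma]{Ma} S.~Ma'u, \emph{Gluing pseudoholomorphic quilted disks}, arXiv:0909.3339.

\bibitem[MW]{MW} S.~Ma'u and C.~Woodward, \emph{Geometric realizations of the multiplihedra}, Compos.~Math.~\textbf{146} (2010), 1002--1028.

\bibitem[NWZ]{NWZ} K.~L.~Nguyen, C.~Woodward and F.~Ziltener, \emph{Morphisms of CohFT algebras and quantization of the Kirwan map}, arXiv:0903.4459.

\bibitem[Pa]{Pa} J.~Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom.~Topol.~\textbf{20} (2016), 779--1034.

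\bibitem[PS]{PS} C.~Peters and J.~Steenbrink, \emph{Mixed Hodge Structures}, Springer, 2008.

\bibitem[PT]{PT} D.~Pomerleano and C.~Teleman, \emph{Quantization commutes with reduction again: the quantum GIT conjecture I}, arXiv:2405.20301.

\bibitem[TZ]{TZ} R.~J.~Tessler and Y.~Zhao, \emph{The point insertion technique and open $r$-spin theories I: moduli and orientation}, arXiv:2310.13185.

\bibitem[To]{To} B.~Totaro, \emph{Chow groups, Chow cohomology, and linear varieties}, Forum Math.~Sigma \textbf{2} (2014), e17.

\bibitem[WW]{WW} K.~Wehrheim and C.~Woodward, \emph{Pseudoholomorphic quilts}, J.~Symplectic Geom.~\textbf{13} (2015), 849--904.

\bibitem[Wo]{Wo} C.~Woodward, \emph{Quantum Kirwan morphism and Gromov--Witten invariants of quotients I, II, III}, Transform.~Groups \textbf{20} (2015), 507--556, 881--920, 1155--1193.

\bibitem[Xi]{Xi} Y.~Xiao, \emph{Moment Lagrangian correspondences are unobstructed after bulk deformation}, arXiv:2405.11169.

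\bibitem[Xu]{Xu} G.~Xu, \emph{Quantum Kirwan map and quantum Steenrod operation}, arXiv:2405.12902.

\bibitem[Zi]{Zi} F.~Ziltener, \emph{A Quantum Kirwan Map: Bubbling and Fredholm Theory for Symplectic Vortices over the Plane}, Mem.~Amer.~Math.~Soc.~\textbf{230} (2014), arXiv:1209.5866.

\end{thebibliography}

\end{document}
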